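\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\qn}{\mathbf{n}}
\newcommand{\mc}{\mathcal}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\negl}{\mathrm{negl}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The dichotomy conjecture for positive-definite\\ H\"ormander-type oscillatory integral operators}
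\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guo, Wang and Zhang conjectured that a H\"ormander-type oscillatory integral operator obeys the bounds of the Fourier restriction conjecture exactly when its phase satisfies Bourgain's condition, and they showed that the condition is necessary. We prove that it is sufficient for positive-definite phases, in every dimension $n\ge 3$ and in the whole range $q>\frac{2n}{n-1}$. For phases of arbitrary signature, we prove that Bourgain's condition implies the sharp curved Kakeya maximal estimate. The main new point is that Bourgain's condition produces an integrable quaternionic structure on a $3n$-dimensional space of conics. This makes the quaternionic Monge--Amp\`ere method, recently introduced for the Euclidean wave equation, available for families of curves that cannot be straightened.
\end{abstract}

\section{Introduction}

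We begin with the problem posed by H\"ormander in \cite{Hor73}. Let $\phi$ be a smooth real function on the product $B^n\times B^{n-1}$ of open unit balls, and let $a\in C_c^\infty(B^n\times B^{n-1})$. Put
\[
G_0(\bfx;\xi):=\bigwedge_{j=1}^{n-1}\partial_{\xi_j}\nabla_{\bfx}\phi(\bfx;\xi),\qquad \mc G:=G_0\cdot\nabla_{\bfx}.
\]
The standing hypotheses are that, at every point,
\begin{enumerate}
\item[(H1)] $\rank \nabla_{\bfx}\nabla_\xi\phi=n-1$;
\item[(H2)] the symmetric matrix $\mc G\nabla^2_\xi\phi$ is invertible.
\end{enumerate}
If this matrix is positive definite, we say that $(\mathrm{H2}^+)$ holds. H\"ormander's question is whether the operator
\[
T_Nf(\bfx):=\int e^{iN\phi(\bfx;\xi)}a(\bfx;\xi)f(\xi)\,d\xi
\]
satisfies
\begin{equation}\label{hormander}
\|T_Nf\|_q\lesssim N^{-n/q}\|f\|_\infty
\end{equation}
for every $q>\frac{2n}{n-1}$. The Fourier restriction problem and the Bochner--Riesz problem both lead to operators of this form.

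The answer is yes for $n=2$ \cite{Hor73}. For $n=3$, Bourgain \cite{Bou91} found that it is no, even for a generic phase satisfying $(\mathrm{H2}^+)$. The largest range of $q$ that is valid for all positive-definite phases was determined by Guth, Hickman and Iliopoulou \cite{GHI19}; its endpoint is $2+\frac{8}{3n}+O(n^{-2})$. It remains to decide which phases behave as H\"ormander expected.

The phase satisfies \emph{Bourgain's condition} at a point if
\begin{equation}\label{bourgain}
\mc G^2\nabla_\xi^2\phi\ \text{ is a multiple of }\ \mc G\nabla^2_\xi\phi
\end{equation}
at that point; see \cite[Theorem 2.1]{GWZ24}. Guo, Wang and Zhang \cite[Theorem 1.1]{GWZ24} proved that if \eqref{bourgain} fails somewhere, then \eqref{hormander} fails for a suitable amplitude whenever $q<\frac{2(2n^2+n-1)}{2n^2-n-2}$. This number exceeds $\frac{2n}{n-1}$. They conjectured that, conversely, Bourgain's condition implies \eqref{hormander} for all $q>\frac{2n}{n-1}$. Under $(\mathrm{H2}^+)$ they obtained the range $q>2+\frac{2.5921}{n}+O(n^{-2})$. Our main result is their conjecture for positive-definite phases.

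\begin{theorem}[Sufficiency of Bourgain's condition]\label{main}
Let $n\ge3$ and let $\phi$ satisfy (H1) and $(\mathrm{H2}^+)$. If Bourgain's condition holds at every point of $\supp(a)$, then
\begin{equation}\label{mainest}
\|T_Nf\|_q\lesssim N^{-n/q}\|f\|_q\qquad\text{for every } q>\frac{2n}{n-1}.
\end{equation}
For $q=\frac{2n}{n-1}$ the same bound holds with an additional factor $C_\epsilon N^\epsilon$, for every $\epsilon>0$.
\end{theorem}

Together with the negative result just quoted, this gives

\begin{corollary}[Dichotomy]
Let $n\ge 3$ and let $\phi$ satisfy (H1) and $(\mathrm{H2}^+)$. Then \eqref{hormander} holds for every amplitude and every $q>\frac{2n}{n-1}$ if and only if Bourgain's condition holds everywhere.
\end{corollary}

The second result concerns the underlying Kakeya problem and makes no assumption on the signature. For $0<\delta<1$ define
\[
T^\delta_{\xi,v}:=\{\bfx:(\bfx;\xi)\in\supp(a),\ |\nabla_\xi\phi(\bfx;\xi)-v|<\delta\},\qquad
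\mc K_\delta f(\xi):=\sup_v\ \delta^{1-n}\int_{T^\delta_{\xi,v}}|f|.
\]

\begin{theorem}[Curved Kakeya maximal estimate]\label{kakeya}
Let $n\ge3$ and let $\phi$ satisfy (H1) and (H2). If Bourgain's condition holds at every point of $\supp(a)$, then for every $\epsilon>0$,
\[
\|\mc K_\delta f\|_{L^n(\R^{n-1})}\lesssim_\epsilon\delta^{-\epsilon}\|f\|_{L^n(\R^n)}.
\]
\end{theorem}

Bourgain's condition is necessary for this estimate as well, and its sufficiency had been conjectured; see the introduction of \cite{GGNSZ26}. We do not prove \eqref{mainest} for indefinite phases. That statement includes the restriction conjecture for hyperbolic paraboloids, and Lemma \ref{current} below uses definiteness in an essential way.

\medskip

Let us describe the closest earlier work. Nadjimzadah \cite{Nad25} reduced the sticky case of the curved Kakeya problem under Bourgain's condition to the sticky case for lines. He also found positive-definite phases satisfying \eqref{bourgain} whose curves are not mapped to lines by any diffeomorphism. In \cite{Nad26} he lifted certain curved Kakeya sets to linear ones in higher dimensions. Guo, Guth, Nadjimzadah, Shen and Zhang \cite{GGNSZ26} showed that the surfaces needed for Wolff's hairbrush argument exist only when the curves can be straightened. For general phases in $\R^3$ satisfying \eqref{bourgain}, the exponent they record for the maximal function is $7/3$, against the exponent $3$ of Theorem \ref{kakeya}.

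For constant coefficients, OpenAI \cite{OAI26} recently gave a proof of the Euclidean local smoothing conjecture in all dimensions, and hence of the classical Bochner--Riesz, restriction and Kakeya conjectures. An exposition is given by X.~Wang \cite{Wan26}. We owe three ideas to that proof. Each real coordinate is enlarged to a point of $\R^3$. A quaternionic Monge--Amp\`ere operator on the enlarged space produces the exponent $\frac{2n}{n-1}$. Finally, the Gaussian transform of a wave gives a positive divergence-free tensor, which is used through a comparison argument in the complement of a line in $\R^3$. Our Lemmas \ref{cylinder} and \ref{current} are versions of the corresponding steps of \cite{OAI26}. We prove them in the form we need, and no result of \cite{OAI26} is assumed.

\medskip

We end the introduction with an outline of the proof. The method of \cite{OAI26} is tied to the affine structure of space. A line $\sigma\mapsto X+\sigma v$ makes sense for $\sigma\in\R^3$, whereas a curve does not. Moreover, the method cannot be stable under general perturbations of the phase, because the conclusion is not. We proceed in three steps.

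First, Bourgain's condition allows us to continue each characteristic curve, to arbitrarily high order, to a complete Riemann sphere in a space made of two charts. The gluing map of the charts is a small perturbation of the identity and carries all the information about the curves. This is a twistor construction in the spirit of Penrose \cite{Pen76} and Grossman \cite{Gro00}. A coordinate-free description of Bourgain's condition is also given in Tao's appendix to \cite{GGNSZ26}.

Second, we regard a point $(x,z)$ of $\R^n\times\C^n=(\R^3)^n$ as the conic $x+\frac12(z\zeta-\bar z\zeta^{-1})$, and we deform these conics together with the gluing map. The space of deformed conics carries an exactly integrable structure, of the kind studied by Bielawski \cite{Bie06}. Each curve lifts to a three-dimensional submanifold formed by its double covers. Integrability gives a Monge--Amp\`ere operator that can be integrated by parts. In place of the fibrewise Dirichlet problems of \cite{OAI26}, we solve a single obstacle problem on the whole space. To each set $E\subset \R^n$ it associates a weight that equals $1$ over $E$, is superharmonic along every lifted curve, and has $L^n$ norm controlled by $|E|^{1/n}$.

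Third, we estimate $\int_E|T_Nf|^2$ by iterating a weighted $L^2$ inequality from large frequency caps to small ones. Each step takes place in a tube in which, after rescaling, both the phase and the quaternionic structure are almost flat. For the phase, this is the familiar mechanism of \cite{BHS20}.

\medskip

\noindent{\bf Structure of the paper.} Section \ref{sec:normal} contains the normal form that follows from Bourgain's condition. In Section \ref{sec:conics} we construct the space of conics, and in Section \ref{sec:weight} the weight. In Section \ref{sec:lines} we study the weight near a curve and prove Theorem \ref{kakeya}. Section \ref{sec:flat} contains a weighted estimate for the free Schr\"odinger equation, and Section \ref{sec:finish} completes the proof of Theorem \ref{main}.

\medskip

\noindent{\bf Notation.} We write $d=n-1$, $p_0=\frac{2n}{n-1}$ and $X=(X',X_n)$. We fix $\epsilon>0$, small in terms of $n$, and take $N$ large. Put
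\[
\eta=N^{-\epsilon},\qquad L=\log N,\qquad K=\text{a power of $2$ in }[N^{\epsilon^2},2N^{\epsilon^2}).
\]
An exponent called $C$ depends only on $n$, so we may always assume $K^C\le\eta^{-1/100}$. Implicit constants may depend on $n$, $\epsilon$, finitely many derivatives of $\phi$ and $a$, lower bounds in (H1) and (H2), and the distance from $\supp(a)$ to the boundary. By $A\lessapprox B$ we mean $A\lesssim K^{C\epsilon}B$.

A quantity is \emph{negligible}, written $\negl$, if it is $O(N^{-M})$ with $M$ as large as we wish. The choice of $M$ depends only on $n$, and negligible terms may be multiplied by $N^C$. The coefficients of a Laurent series are called its \emph{modes}. We write $\avg$ for a mean value.

\section{Bourgain's condition and a normal form}\label{sec:normal}

\subsection{Lines defined by a gluing map}

A \emph{gluing map} is a map $F:\C^d\times(\C\setminus\{0\})\to\C^n$ whose components are real polynomials in $X'$, $X_n$ and $1/X_n$, with degrees and coefficients $O(1)$. Let $R=10^4$. For $X\in\C^n$ and $V\in\C^d$ with $|X|,|V|\le10$, we look for
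\[
\ell(\sigma)=X+\sigma(V,1)+g(\sigma),\qquad g(\sigma)=\sum_{k\ge2}g_k\sigma^k,
\]
such that
\begin{equation}\label{Fline}
\ell+\eta F(\ell)\ \text{ has no modes $k\ge2$ on the circle } |\sigma|=R.
\end{equation}
This says that $g=-\eta\Pi_{\ge2}F(\ell)$, where $\Pi_{\ge 2}$ keeps the modes $k\geq 2$. In the Wiener algebra with norm $\sum|g_k|R^k$, the component $\ell_n$ is invertible when $\|g\|\le1$. Hence the equation is a contraction on the unit ball. We call its solution $\ell_{X,V}$ the \emph{line} with base point $X$ and slope $V$.

By Cauchy's theorem and uniqueness, every radius in $[R/10,100R]$ gives the same solution. The line is holomorphic in $(X,V)$, and it has real coefficients when $X$ and $V$ are real. For $|X|,|V|\le5$ we therefore have
\begin{equation}\label{linebound}
|g(\sigma)|+|\nabla_{X,V}\,g(\sigma)|\lesssim\eta|\sigma|^2.
\end{equation}

Condition \eqref{Fline} means that $\ell+\eta F(\ell)$ extends holomorphically to the outside of the circle, with at most a simple pole at infinity. This property survives affine changes of $\sigma$. Thus, for $|X|,|V|,|t|\le2$,
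\begin{equation}\label{rebase}
\ell_{[t]}(\sigma):=\ell(t+\kappa\sigma),\qquad \kappa=1/\partial_\sigma\ell_n(t)=1+O(\eta),
\end{equation}
is again a line, now with base point $\ell(t)$.

Let
\[
\D:=\{X\in\R^n:|X'|\le1/2,\ |X_n-1|\le\eta\},
\]
and let $c\D$ be its dilate by $c$ about its center. Take $X\in\D$ and $\omega\in\R^d$ with $|\omega|\le1/2$. By the implicit function theorem there is a unique slope
\begin{equation}\label{slope}
V(X,\omega)=\frac{X'-\omega}{X_n}+O(\eta)\qquad\text{(in $C^1$)}
\end{equation}
for which the line $\ell^{X,\omega}:=\ell_{X,V(X,\omega)}$ passes through $(\omega,0)$. If $\ell=\ell^{X,\omega}$ and $\ell(t)\in\D$, then uniqueness gives $\ell_{[t]}=\ell^{\ell(t),\omega}$.

\subsection{The normal form}

The following proposition is the only place where Bourgain's condition is used.

\begin{proposition}\label{normal}
Let $\phi$ satisfy (H1), (H2), and Bourgain's condition on $\supp(a)$. Let $(\bfx_0;\xi_0)\in\supp(a)$. There are a gluing map $F$, an affine change of variables $\xi\mapsto\omega$, and a diffeomorphism $\bfx\mapsto X$ from a neighborhood of $\bfx_0$ onto a neighborhood of $\D$, such that
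\[
\phi(\bfx;\xi)=\eta^2\psi(X,\omega)+(\text{a function of }\bfx)+(\text{a function of }\xi)
\]
and the following hold for $X\in\D$ and $|\omega|\le1/2$.
\begin{enumerate}
\item[(i)] There is a diagonal matrix $\Sigma$ with diagonal entries $\pm1$ such that
\[
\psi(X,\omega)=\frac{\langle\Sigma(X'-\omega),X'-\omega\rangle}{2X_n}+O(\eta)\quad\text{in $C^k$, for every $k$.}
\]
Under $(\mathrm{H2}^+)$ we can take $\Sigma=I$.
\item[(ii)] The difference $\nabla_\omega\psi(\ell^{X,\omega}(\sigma),\omega)-\nabla_\omega\psi(X,\omega)$ is negligible for all real $\sigma$ with $\ell^{X,\omega}(\sigma)\in\D$.
\end{enumerate}
The two changes of variables have derivatives $O(1/\eta)$, and their inverses have derivatives $O(1)$. For some $c_0\gtrsim1$, they map the balls of radius $c_0\eta$ about $\bfx_0$ and $\xi_0$ into $\frac1{10}\D$ and $\{|\omega|\le\frac1{10}\}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{normal}]
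\underline{Step 1. Polynomial dependence on the curve parameter.} Move $(\bfx_0;\xi_0)$ to the origin. Subtract functions of $\bfx$ and of $\xi$ so that $\phi(0;\xi)=\phi(\bfx;0)=0$. After a linear change in $\xi$, we have $\mc G\nabla_\xi^2\phi(0;0)=-\Sigma$. Here we keep the vector field $\mc G$ fixed up to sign, and in the definite case we choose the sign so that $\Sigma=I$. Define
\[
v=-\Sigma\nabla_\xi\phi,\qquad H=-\Sigma\nabla_\xi^2\phi,\qquad c=\tfrac1d\operatorname{tr}H.
\]
These vanish at the origin. We have $\mc G\xi=\mc Gv=0$, and $\mc Gc=1$ at the origin. By (H1), $(\xi,v,c)$ are therefore local coordinates on the space of pairs $(\bfx;\xi)$, and $\mc G$ is a nonvanishing multiple of $\partial_c$.

Bourgain's condition now reads $\partial_c^2H=\lambda\,\partial_cH$, and taking traces gives $\lambda=0$. Thus $\partial^2_cH$ vanishes on the open set $\{a\ne0\}$, and so it vanishes to infinite order at the origin. At the level of Taylor series,
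\[
H=H^0(\xi,v)+cH^1(\xi,v),\qquad H^0(0)=0,\quad H^1(0)=I.
\]
This form of Bourgain's condition appears in \cite{Nad25}.

Let $D_j$ denote differentiation in $\xi_j$ with $\bfx$ fixed, and let $H_j$ be the $j$-th column of $H$. Then
\[
D_j=\partial_{\xi_j}+H_j\cdot\partial_v+\gamma_j\partial_c,\qquad\gamma_j=D_jc,
\]
and these vector fields commute. The identity $D_iH_j=D_jH_i$ shows that $\gamma_iH^1_j-\gamma_jH_i^1$ is a polynomial of degree at most $2$ in $c$, with coefficients in $\R[[\xi,v]]$. Since $H^1$ is invertible and $d\ge2$, each $\gamma_j$ is such a polynomial.

\medskip
\noindent\underline{Step 2. Two charts.} In this step $\eta$ is a formal variable. Substitute
\[
\xi=\eta\omega,\qquad v=\eta(\omega+b),\qquad c=1-1/t,\qquad \tilde t=1/t.
\]
By Step 1,
\begin{equation}\label{lax}
t\eta D_j=t\partial_{\omega_j}-\partial_{b_j}+\eta\,(P_j\cdot\partial_b+tQ_j\partial_t),
\end{equation}
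where $P_j$ and $Q_j=t^2\gamma_j$ are polynomials in $t$ of degrees at most $1$ and $2$, with coefficients in $\R[\omega,b][[\eta]]$.

Solve \eqref{lax} for the derivatives $\partial_{b_j}$. This gives vector fields $\partial_{b_j}-t\partial_{\omega_j}+O(\eta)$ with the same span and with coefficients in $\R[\omega,b,t][[\eta]]$, in which the error terms involve only $\partial_\omega$ and $\partial_t$. They commute, because after inverting $t$ their commutators lie in their span and have no $\partial_b$ component. We apply the polynomial Poincar\'e lemma at each order in $\eta$, in the coordinates $(\omega+tb,b,t)$. This gives a unique $Y\in\R[\omega,b,t][[\eta]]^n$ with
\[
D_jY=0,\qquad Y|_{b=0}=(\omega,t).
\]
It satisfies $Y=(\omega+tb,t)+O(\eta)$. At $t=0$ the fields \eqref{lax} span the $b$ directions, so $Y|_{t=0}=(\omega,0)$.

Because of the degree bounds on $P_j$ and $Q_j$, the commuting fields $\eta D_j=\partial_{\omega_j}-\tilde t\partial_{b_j}+O(\eta)$ have coefficients in $\R[\omega,b,\tilde t\,][[\eta]]$ when written in the coordinates $(\omega,b,\tilde t)$. In the same way we obtain $\tilde Y\in\R[\omega,b,\tilde t\,][[\eta]]^n$ with
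\[
D_j\tilde Y=0,\qquad \tilde Y=(b+\tilde t\omega,\tilde t)+O(\eta).
\]
Then $Y^\infty:=(\tilde Y',1)/\tilde Y_n$ has coefficients in $\R[\omega,b,t,1/t]$, is annihilated by the $D_j$, and equals $(\omega+tb,t)+O(\eta)$. Define $F$ by
\[
Y^\infty|_{b=0}=(\omega,t)+\eta F(\omega,t).
\]
A series annihilated by the $D_j$ is determined by its restriction to $b=0$. Hence
\begin{equation}\label{glue}
Y^\infty=Y+\eta F(Y).
\end{equation}

Let $\tilde t_0\in\eta\R[\omega,b][[\eta]]$ be the solution of $\tilde Y_n(\omega,b,\tilde t_0)=0$. Substitute $\tilde t=\sigma^{-1}+\tilde t_0$, that is, $t=\sigma/(1+\tilde t_0\sigma)$. Then $Y$ becomes a series $\ell^{\rm form}\in\R[\omega,b,\sigma][[\eta]]^n$ with $\ell^{\rm form}|_{\sigma=0}=(\omega,0)$. Also, $\tilde Y_n$ becomes $\sigma^{-1}$ times a unit of $\R[\omega,b,\sigma^{-1}][[\eta]]$. So $Y^\infty$ has no modes $k\ge2$ in $\sigma$, and by \eqref{glue}, $\ell^{\rm form}$ is a formal solution of \eqref{Fline}.

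\medskip
\noindent\underline{Step 3. Truncation.} Choose $m$ so that $\eta^m$ is negligible, and truncate all these series at order $m$. Then $F$ is a gluing map. For $|\omega|,|b|\le2$, the truncation of $\ell^{\rm form}$ solves \eqref{Fline} up to a negligible error. By the contraction property, after $\sigma$ is rescaled by a factor $1+O(\eta)$, it is within a negligible distance of a line with base point $(\omega,0)$.

Regard the truncated $Y$ as a function of $(\bfx;\xi)$, and define $X(\bfx):=Y(\bfx;0)$. Where $|\bfx|,|\xi|\lesssim\eta$, the coefficients of $D_j$ differ negligibly from their truncated Taylor series. So $D_jY$ is negligible there, and so is $Y(\bfx;\xi)-X(\bfx)$.

Consider a characteristic curve, on which $\xi$ and $v$ are constant and $|c|\lesssim\eta$. We have shown that its image under $X$ lies within a negligible distance of a line through $(\omega,0)$. If the image contains $X_0\in\D$, then by \eqref{slope} this line may be taken to be $\ell^{X_0,\omega}$. The image runs across the whole range of $X_n$ in $\D$, and $\nabla_\omega\psi$ is constant on it. Thus (ii) follows once (i) is known.

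Put $X^\flat=(tb,t)|_{\xi=0}$. Then $X=X^\flat+O(\eta)$ in $C^k$ as a function of $X^\flat$, and $X(0)=(0,1)$. This gives the assertions about the changes of variables. Taylor's formula gives
\[
-\phi=\langle\Sigma v(\bfx;0),\xi\rangle+\tfrac12\langle\Sigma H(\bfx;0)\xi,\xi\rangle+O(|\xi|^3).
\]
Here $H(\bfx;0)=cI+O(|v|)$, up to a function of $c$ that vanishes to infinite order at $0$. On any region $|X'|\lesssim1$, $|X_n-1|\lesssim\eta$ we therefore have, in $C^k$,
\[
\eta^{-2}\phi=-\frac{\langle\Sigma X',\omega\rangle}{X_n}-\frac12\Big(1-\frac1{X_n}\Big)\langle\Sigma\omega,\omega\rangle+O(\eta).
\]
Adding $\langle\Sigma X',X'\rangle/(2X_n)+\langle\Sigma\omega,\omega\rangle/2$ gives (i).
\end{proof}

\section{The space of conics}\label{sec:conics}

Fix a gluing map $F$. We write points of $\R^n\times\C^n=(\R^3)^n$ as $y=(x,z)$, with $y_j=(x_j,z_j)\in\R^3$, and we put $s=|z_n|$. We work on
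\[
\mc M:=\{|x|<10,\ |z'|<10s,\ 0<s<10\}.
\]
For $e=(e',e'')\in\C^n\times\C^n$, let $Je=(-\overline{e''},\overline{e'})$, and define the flat vector fields
\[
Z^{0\flat}_e=2e'\cdot\partial_z+e''\cdot\partial_x,\qquad Z_e^{1\flat}=-e'\cdot\partial_x+2e''\cdot\partial_{\bar z}.
\]
We use the same notation on $\R^3$, where the variable is $T=(t,\tau)\in\R\times\C$ and $e\in\C^2$.

From now on, all lines have real base point and slope, with $|X|,|V|\le2$. The \emph{lift} of a line $\ell$ is the map $\hat\ell(T)=(x,z)$, $|T|\le3$, where $x$ and $z/2$ are the modes $0$ and $1$ of
\begin{equation}\label{double}
\zeta\mapsto\ell\big(t+\tfrac12(\tau\zeta-\bar\tau\zeta^{-1})\big).
\end{equation}
For each $\zeta$, the expression \eqref{double} is harmonic in $T$, so $\hat\ell$ is harmonic. By \eqref{linebound},
\[
\hat\ell(T)=\big(X+t(V,1),\ \tau(V,1)\big)+O(\eta)\quad\text{in }C^k,
\]
and the error in the $z$ component is $O(\eta|\tau|)$.

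\begin{proposition}\label{conics}
There are smooth complex vector fields $Z_e^0,Z_e^1$ on $\mc M$, linear in $e\in\C^{2n}$, with the following properties.
\begin{enumerate}
\item[(1)] $|\partial^\alpha(Z_e^i-Z_e^{i\flat})|\lesssim_\alpha\eta s^{-|\alpha|}|e|$. Moreover, $Z_e^0-Z_e^{0\flat}$ involves only $\partial_{\bar z}$, and $Z^1_e-Z_e^{1\flat}$ involves only $\partial_z$.
\item[(2)] $Z^1_{Je}=\overline{Z^0_e}$ and $Z^0_{Je}=-\overline{Z^1_e}$.
\item[(3)] $[Z_e^0+\zeta Z_e^1,Z_f^0+\zeta Z_f^1]=0$ for all $e,f\in\C^{2n}$ and $\zeta\in\C$.
\item[(4)] For every line $\ell$ there are linear maps $\mathbf e(T):\C^2\to\C^{2n}$, with bounded derivatives in $T$, such that for $\tau\neq 0$ the differential of $\hat\ell$ sends $Z_e^{i\flat}$ to $Z^i_{\mathbf e(T)e}$, for $i=0,1$ and $e\in\C^2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{conics}]
Let $r=R/s$. On the annulus $r^{-1}\le|\zeta|\le r$ we look for a \emph{conic}
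\[
\mc C(y,\zeta)=x+\tfrac12(z\zeta-\bar z\zeta^{-1})+\sum_{|k|\ge2}g_k(y)\zeta^k
\]
such that $\mc C+\eta F(\mc C)$ has no modes $k\ge2$ on the outer circle and no modes $k\le-2$ on the inner circle. On each circle, $\mc C_n$ is dominated by a single term of modulus $R/2$. As before, we have a contraction for the norm $\sum|g_k|r^{|k|}$. Its fixed point has norm $O(\eta)$ and is unique in the unit ball. By uniqueness,
\begin{equation}\label{real}
\mc C(y,-1/\bar\zeta)=\overline{\mc C(y,\zeta)}.
\end{equation}
Changing $r$ by a factor of at most $2$ does not change the solution, so $r$ may be frozen near a given point. Then $\mc C$ is holomorphic in $(x,z,\bar z)$, treated as independent complex variables, on a ball of radius $s/10$ about that point.

We now linearize. For bounded integers $j\le k$, let $\mc N[j,k]$ be the space of $\C^n$-valued Laurent series $Q$, absolutely convergent on the annulus, such that $(I+\eta\nabla F(\mc C))Q$ has no modes above $k$ on the outer circle and no modes below $j$ on the inner circle. Clearly $\zeta\mc N[j,k]=\mc N[j+1,k+1]$. A contraction for the norm $\sum_m|Q_m|r^{|m-(j+k)/2|}$ shows that
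\begin{equation}\label{free}
\text{each choice of the modes $Q_j,\dots,Q_k$ determines exactly one } Q\in\mc N[j,k].
\end{equation}
The remaining part of $Q$ is smaller, in that norm, by a factor $O(\eta)$. In particular, $Y\mapsto Y\mc C$ is an isomorphism from the complexified tangent space at $y$ onto $\mc N[-1,1]$.

Given $e$, let $Q\in\mc N[-1,0]$ have $Q_0=-e'$ and $Q_{-1}=-e''$. Both $Q$ and $\zeta Q$ lie in $\mc N[-1,1]$, so we may define the vector fields by
\[
Z_e^1\mc C=Q,\qquad Z_e^0\mc C=-\zeta Q.
\]
Reading off the modes $-1,0,1$, we find
\[
Z_e^0=Z_e^{0\flat}+2Q_{-2}\cdot\partial_{\bar z},\qquad Z_e^1=Z_e^{1\flat}+2Q_1\cdot\partial_z.
\]
Here $Q_{-2}$ and $Q_1$ are $O(\eta|e|)$ on the complex ball of radius $s/10$, so (1) follows from Cauchy's estimates. By \eqref{real}, the series $\zeta^{-1}\overline{Q(-1/\bar\zeta)}$ lies in $\mc N[-1,0]$. It is the element that corresponds to $Je$, and this gives (2).

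The field $Z_e^0+\zeta Z_e^1$ annihilates $\mc C(\cdot,\zeta)$, and hence so does the commutator in (3). Write this commutator as $Y^0+\zeta Y^1+\zeta^2Y^2$, and put $Q^i=Y^i\mc C\in\mc N[-1,1]$. Then
\[
Q^0+\zeta Q^1+\zeta^2Q^2=0.
\]
It follows that $\zeta^2Q^2\in\mc N[1,3]\cap\mc N[-1,2]$, that is, $Q^2\in\mc N[-1,0]$. By (1), $Y^2=[Z_e^1,Z_f^1]$ annihilates $x$ and $\bar z$. So the modes $-1$ and $0$ of $Q^2$ vanish, and $Q^2=0$ by \eqref{free}. Now $Q^0=-\zeta Q^1$ lies in $\mc N[0,1]$, and $Y^0=[Z_e^0,Z_f^0]$ annihilates $x$ and $z$. Hence $Q^0=Q^1=0$, which proves (3).

Finally, the argument of $\ell$ in \eqref{double} has simple poles at $\zeta=0$ and $\zeta=\infty$, and it has modulus at least $R/3$ off the annulus. By \eqref{Fline} and uniqueness, \eqref{double} is the conic $\mc C(\hat\ell(T),\zeta)$. Let $e\in\C^2$, and let $Q$ be the result of applying $Z_e^{1\flat}$ to \eqref{double}. Applying $Z_e^{0\flat}$ gives $-\zeta Q$. Both are derivatives of a family of conics, so both lie in $\mc N[-1,1]$. Hence $Q\in\mc N[-1,0]$, and (4) holds with $\mathbf e(T)e=-(Q_0,Q_{-1})$.
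\end{proof}

We next define the analogue of the Baston operator, following the formalism of Alesker \cite{Ale12} and Wan and Wang \cite{WW17}. By a \emph{form} we mean a function on $\mc M$ whose values are alternating forms on $\C^{2n}$. Let $e_m$ be the standard basis and $e^m$ the dual basis. Put
\[
d_i\alpha=\sum_{m=1}^{2n}e^m\wedge Z^i_{e_m}\alpha\quad(i=0,1),\qquad\mc Bu=d_0d_1u.
\]
By (3), we have $d_0^2=d_1^2=d_0d_1+d_1d_0=0$. By (1), the forms $d_1x$, $d_1\bar z$ and $d_0z$ are constant. So $\mc B$ annihilates all coordinate functions and has no first-order terms. For real $u$, property (2) now gives
\begin{equation}\label{Le}
\mc Bu(e,Je)=\nabla^2u(Z_e^0,\overline{Z_e^0})+\nabla^2u(Z_e^1,\overline{Z_e^1})=:\mc L_eu.
\end{equation}
We write $\mc L^\flat_e$ for the same operator built from the flat vector fields. On functions of $y_n$ alone, $\mc L_e^\flat$ is $|e_n'|^2+|e''_n|^2$ times the Laplacian of $\R^3$.

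Call a $2$-form $\beta$ \emph{real} if $\beta(Je,Jf)=\overline{\beta(e,f)}$, and write $\beta\ge0$ if in addition $\beta(e,Je)\ge0$ for all $e$. For real $u$, the form $\mc Bu$ is real and $d_0u\wedge d_1u\ge0$. We use the following linear algebra, for which see \cite{Ale12,WW17}. Forms of top degree can be identified with numbers in such a way that every product of $n$ nonnegative $2$-forms is nonnegative. If $\beta\geq 0$, then $\beta^n=0$ exactly when $\beta(e,Je)=0$ for some $e\ne0$. Forms of top degree are integrated against Lebesgue measure.

\section{Construction of the weight}\label{sec:weight}

Fix $N^{-1}\le\delta\le\eta^3$ and a nonempty set $E\subset\D$. Let $E_\delta$ be the $\delta$-neighborhood of $E$, and let
\[
\Omega:=\{|x|<3,\ |z'|<3s,\ \delta/10<s<3\}.
\]

\begin{proposition}\label{weight}
There is a function $U\in C^{1,1}(\Omega)$ with $0\le U\le1$ such that
\begin{enumerate}
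\item[(a)] $\mc L_eU\le0$ almost everywhere, for every $e$;
\item[(b)] $U=1$ at all points of $\Omega$ with $\dist(x,E)\le10\delta$ and $s\le10\delta$;
\item[(c)] $\displaystyle\int_\Omega U^n\,|y_n|^{-1}s^{-2n}\,dy\lesssim L^{3n}|E_\delta|$.
\end{enumerate}
\end{proposition}

The function $-U$ will be an envelope, as in the complex theory of Bedford and Taylor \cite{BT82}. We first choose a domain and an obstacle. Define
\[
\varrho=|x|^2+|z'/z_n|^2+s^2+\frac{\delta^2}{100s^2}+\frac{(\log s)^2}{L^2},\qquad\Omega'=\{\varrho<40\}.
\]
Then $\varrho<30$ on $\Omega$, the closure of $\Omega'$ is a compact subset of $\mc M$, and $s\gtrsim\delta$ on $\Omega'$.

On functions of $z$ alone, $\mc L_e^\flat$ is four times the sum of the Levi forms at $e'$ and $\overline{e''}$. The first term of $\varrho$ is convex and the others are plurisubharmonic in $z$. The second and the last together have Levi form
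\[
|d(z'/z_n)|^2+\frac{|dz_n|^2}{2L^2s^2}\gtrsim \frac{|dz|^2}{L^2s^2}.
\]
Since $|\partial^\alpha\varrho|\lesssim s^{-|\alpha|}$, Proposition \ref{conics}(1) gives
\begin{equation}\label{strict}
\mc L_e\varrho\gtrsim L^{-2}s^{-2}|e|^2\qquad\text{on }\Omega'.
\end{equation}

Choose a smooth function $0\le w\le1$ that equals $1$ on the set in (b), satisfies $|\nabla^2w|\lesssim\delta^{-2}$, and is supported where $\varrho<30$, $\dist(x,E)\le20\delta$ and $s\le20\delta$. Then
\begin{equation}\label{suppw}
|\supp w|\lesssim\delta^{2n}|E_\delta|.
\end{equation}
Choose a smooth function $\chi(r)\ge\max(0,r-31)$, with equality for $r\le30$ and for $r\ge32$. Put
\[
f_+=\chi(\varrho)-w,\qquad f_-=\max(-1,\varrho-31).
\]
Then $f_-\le f_+$, with equality on $\{\varrho\ge32\}$.

\begin{lemma}\label{envelope}
There is a function $u\in C^{1,1}(\Omega')$ with $f_-\le u\le f_+$, such that $\mc Bu\ge0$ almost everywhere, and $(\mc Bu)^n=0$ almost everywhere on $\{u<f_+\}$.
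\end{lemma}

We assume this lemma for the moment and prove the proposition. The integration by parts is modeled on an argument of B\l ocki \cite{Blo93}.

\begin{proof}[Proof of Proposition \ref{weight}]
Let $U=\max(-u,0)$. On $\Omega$ we have $-1\le u\le-w$, so $U=-u$ there, and (a) and (b) hold. On the set $\{u=f_+<0\}$, which lies in $\supp w$, we have $\nabla^2u=-\nabla^2w$ almost everywhere. Therefore
\begin{equation}\label{mass}
(\mc Bu)^n\lesssim\delta^{-2n}\mathbf 1_{\supp w}\qquad\text{almost everywhere on }\{u<0\}.
\end{equation}

Call a smooth function $\varphi<0$ on $\Omega'$ \emph{admissible} if
\[
|\nabla\varphi|\lesssim|\varphi|s^{-1},\qquad\mc L_e\varphi\gtrsim L^{-3}|\varphi|s^{-2}|e|^2.
\]
Let $\varphi$ be admissible, and let $\Xi$ be a product of $n-1$ nonnegative forms $\mc Bu_j$ with $u_j\in C^{1,1}$. We claim that for $1\le m\le n$,
\begin{equation}\label{blocki}
\int U^m\,\mc B\varphi\wedge\Xi\le2m\int_{\{u<0\}}|\varphi|\,U^{m-1}\,\mc Bu\wedge\Xi.
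\end{equation}

To prove this, let $\vartheta_i=\sum_k(\operatorname{div}Z^i_{e_k})e^k$. Then $\int d_i\alpha=-\int\vartheta_i\wedge\alpha$ for compactly supported forms $\alpha$ of degree $2n-1$. Also $|\vartheta_i|+s|\nabla\vartheta_i|\lesssim\eta/s$. If the $u_j$ are smooth, then $d_0\Xi=d_1\Xi=0$. This is where integrability is needed. For compactly supported $g\in C^{1,1}$, two integrations by parts give
\begin{equation}\label{parts}
\int\varphi\,\mc Bg\wedge\Xi=\int g\,\mc B^*\varphi\wedge\Xi,\qquad\mc B^*\varphi:=-(d_1+\vartheta_1\wedge)(d_0\varphi+\varphi\vartheta_0).
\end{equation}
By mollification, \eqref{parts} remains true for $u_j\in C^{1,1}$.

We have $\mc B^*\varphi=\mc B\varphi+\beta_1+i\beta_2$, where $\beta_1,\beta_2$ are real forms of size $O(\eta|\varphi|s^{-2})$. Admissibility gives $\beta_1\ge-\frac12\mc B\varphi$. So for $g\ge0$,
\[
\frac12\int g\,\mc B\varphi\wedge\Xi\le\int\varphi\,\mc Bg\wedge\Xi.
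\]
Take $g=\gamma(u)$, where $\gamma$ is smooth, convex, nonincreasing, and zero on $[0,\infty)$. This $g$ has compact support because $u\ge f_-$, and $\mc Bg\ge\gamma'(u)\mc Bu$. Since $\varphi<0$, the right side is at most $\int|\varphi||\gamma'(u)|\,\mc Bu\wedge\Xi$. Letting $\gamma(r)$ tend to $\max(-r,0)^m$, we obtain \eqref{blocki}.

By \eqref{strict}, the function $\varphi_0=\varrho-41$ is admissible. So is
\[
\varphi_1=-\big(|y_n|^{-1}\big)^{1-1/L}(41-\varrho)^{1/L}.
\]
Indeed, $\mc L_e^\flat|y_n|^{-1}=0$ and weighted geometric means are concave, so
\[
\mc L_e^\flat\varphi_1\ge\frac{|\varphi_1|}{L(41-\varrho)}\mc L^\flat_e\varrho\gtrsim L^{-3}|\varphi_1|s^{-2}|e|^2.
\]
Since $|y_n|\ge s$, we have $|\partial^\alpha\varphi_1|\lesssim|\varphi_1|s^{-|\alpha|}$, and so we may replace $\mc L_e^\flat$ by $\mc L_e$. Note that $|\varphi_1|\simeq|y_n|^{-1}$ on $\Omega'$, and that this is $O(1)$ on $\supp w$.

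Apply \eqref{blocki} $n-1$ times with $\varphi_0$, and then once with $\varphi_1$. By \eqref{mass} and \eqref{suppw},
\[
\int U^n(\mc B\varphi_0)^{n-1}\wedge\mc B\varphi_1\lesssim\int U\,(\mc Bu)^{n-1}\wedge\mc B\varphi_1\lesssim\int_{\{u<0\}}|\varphi_1|(\mc Bu)^n\lesssim|E_\delta|.
\]
By admissibility, the integrand on the left is $\gtrsim L^{-3n}U^n|y_n|^{-1}s^{-2n}$. This proves (c).
\end{proof}

The proof of Lemma \ref{envelope} uses a monotone approximation scheme. The bound on second derivatives is a discrete form of the method of Krylov \cite{Kry80}. Only qualitative regularity is needed.

\begin{proof}[Proof of Lemma \ref{envelope}]
For $|e|=1$, let $Y_1,\dots,Y_4$ be the real and imaginary parts of $Z_e^0$ and $Z_e^1$. Then $\mc L_eg=\sum_m\nabla^2g(Y_m,Y_m)$. Let $\iota>0$ be small, depending on all other parameters including $N$. Put
\[
S_eg(y)=\frac18\sum_{m=1}^4\sum_\pm g(y\pm\iota Y_m(y)).
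\]
For smooth $g$ we have $S_eg=g+\frac18\iota^2\mc L_eg+O(\iota^3)$. In particular, $S_ef_-\ge f_-$ on $\{\varrho\le35\}$, by \eqref{strict}.

For continuous $g$ with $f_-\le g\le f_+$, define $\mc Tg=\min(f_+,\min_eS_eg)$ on $\{\varrho\le35\}$, and $\mc Tg=f_+$ elsewhere. Then $f_-\le\mc Tg\le f_+$. So $\mc Tg=f_+$ on $\{\varrho\ge32\}$, and $\mc Tg$ is continuous.

For $p,q\in\R^{3n}$, put
\[
\|(p,q)\|=(\delta^{-2}|p|^4+|q|^2)^{1/2},\qquad\mc J(y,p,q)=M_0(41-\varrho(y))\|(p,q)\|.
\]
Call $g$ \emph{good} if at each $y\in\Omega'$ it is touched from above by a $C^2$ function $\tilde g$, defined near $y$, with
\begin{equation}\label{jet}
\nabla^2\tilde g(y)(p,p)+\nabla\tilde g(y)\cdot q\le\mc J(y,p,q)\qquad\text{for all }p,q.
\end{equation}
Choose $M_0$, independent of $\iota$, so that $\tilde g=f_+$ satisfies \eqref{jet} everywhere.

We claim that $\mc T$ preserves goodness. Where $\mc Tg(y)=f_+(y)$, we use $f_+$ as the touching function. Otherwise $\mc Tg(y)=S_eg(y)$ for some $e$. We then take touching functions for $g$ at the eight points $y\pm\iota Y_m(y)$, compose them with the maps $\mathrm{id}\pm\iota Y_m$, and average. By the chain rule, it suffices to show that the average of $\mc J$ over the eight points
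\begin{equation}\label{eight}
(y,p,q)\pm\iota\big(Y_m,\ \nabla Y_m\,p,\ \nabla Y_m\,q+\nabla^2Y_m(p,p)\big)
\end{equation}
is at most $\mc J(y,p,q)$.

By homogeneity under $(p,q)\mapsto(\lambda p,\lambda^2q)$, we may assume $\|(p,q)\|=1$. We have $|\nabla Y_m|+\delta|\nabla^2Y_m|\lesssim\eta/s$. Hence the first two $\iota$-derivatives of $\|(p,q)\|$ along \eqref{eight} are $O(\eta/s)$ and $O(\eta^2/s^2)$. The average in question therefore equals
\[
\mc J(y,p,q)+\tfrac18M_0\iota^2\big(-\mc L_e\varrho+O(\eta s^{-2})\big)+O(\iota^3),
\]
and the claim follows from \eqref{strict}.

Good functions are locally Lipschitz and semiconcave, with constants independent of $\iota$. So the decreasing sequence $\mc T^kf_+$ converges uniformly to a function $u_\iota=\mc Tu_\iota$. Along a sequence $\iota\to0$, the $u_\iota$ converge uniformly to a semiconcave function $u$ with $f_-\le u\le f_+$.

Test the inequality $\iota^{-2}(S_eu_\iota-u_\iota)\ge0$ against nonnegative test functions and pass to the limit. This gives $\mc L_eu\ge0$ in the sense of distributions on $\{\varrho<35\}$; on $\{\varrho>32\}$ it follows from \eqref{strict}. The sum of the $\mc L_e$ over a basis is uniformly elliptic. Since $\nabla^2u$ is bounded above, it is bounded, and $u\in C^{1,1}$.

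Finally, let $y_0$ be a point where $u$ is twice differentiable and $u(y_0)<f_+(y_0)$. Suppose that $\mc L_eu(y_0)>0$ for all unit vectors $e$. Then there is a quadratic polynomial $P$ such that $u-P$ has a strict local minimum at $y_0$, and $\mc L_eP>0$ near $y_0$ for all unit $e$. The functions $u_\iota-P$ have local minima at points $y_\iota\to y_0$, on a fixed neighborhood. For small $\iota$ we get
\[
u_\iota(y_\iota)=\min_eS_eu_\iota(y_\iota)\ge u_\iota(y_\iota)+\min_e(S_eP-P)(y_\iota)>u_\iota(y_\iota),
\]
which is absurd. So $\mc L_eu(y_0)=0$ for some $e\neq 0$, at almost every such $y_0$, and there $(\mc Bu)^n=0$.
\end{proof}

\section{The weight near a line: Proof of Theorem \ref{kakeya}}\label{sec:lines}

\subsection{Flattening the weight}

Let $U$ be given by Proposition \ref{weight}. For a line $\ell$, a height $h$ and a width $\rho$, define
\[
\Gamma(P,T)=\Gamma_{\ell,h,\rho}(P,T):=\hat\ell(hT)+\rho(P,0),\qquad P\in(\R^3)^d,\ T\in\R^3.
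\]
Let $B$ be the ball of radius $1/4$ about the point $P=0$, $t=0$, $\tau=1$, and put
\begin{equation}\label{W}
W(\ell;h,\rho):=\inf_{\Gamma(B)}U.
\end{equation}

We identify $\R$ with the axis $\tau=0$ in $\R^3$, and likewise $\R^d$ with a subspace of $(\R^3)^d$. For $\nu\in\R^d$ we write $\nu T=(\nu_jT)_{j\le d}$. For $x\in\R^d$, $t\in\R$, $|\nu|\le n$ and $k,l\ge1$, define the \emph{box}
\[
\fB(x,t,\nu;k,l):=\{(P,T):|P-x-\nu(T-t)|<l,\ |T-t|<4k,\ |\tau|>k/4\}.
\]
Below, $c_n>0$ is a small dimensional constant.

\begin{proposition}\label{flatten}
Let $\ell$ be a line, and let $10\le A\le K^4$, $\delta\le h\le c_n/A$ and $0<\rho\le\eta h$. There is a smooth function $u\ge0$ on $\B=\{|P|,|T|<A,\ |\tau|>1/5\}$ with $\|u\|_{C^1}\lesssim1$ and $\mc L^\flat_eu\le0$ for all $e$, which has the following property.

Suppose that $\fB=\fB(x,t,\nu;k,l)\subset\B$. Let $\tilde\ell$ be a line with base point $\ell(ht)+\rho(x,0)$, whose slope exceeds that of $\ell_{[ht]}$ by $\frac\rho h(\nu+O(\eta^{1/2}))$. Then
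\begin{equation}\label{harnack}
\avg_\fB u\ \simeq\ \inf_\fB u\ \simeq\ W(\tilde\ell;kh,l\rho),
\end{equation}
with constants depending only on $n$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{flatten}]
The map $\Gamma$ sends $\{|P|,|T|<C_nA,\ |\tau|>1/9\}$ diffeomorphically into $\Omega$, for any given $C_n$, provided $c_n$ is small. The $P$ component of $\Gamma^{-1}$ has derivative $O(1/\rho)$, and the $T$ component has derivative $O(1/h)$. Let $u_0=U\circ\Gamma$.

\medskip
\noindent\underline{Step 1. The rescaled inequality.} Split $e\in\C^{2n}$ into the parts $e_P\in\C^{2d}$ and $e_T\in\C^2$ that belong to $P$ and $T$. Put $\tilde e=\rho(e_P,0)+h\,\mathbf e(hT)e_T$. Parts (1) and (4) of Proposition \ref{conics} give
\[
Z^i_{\tilde e}(\Gamma(P,T))=\nabla\Gamma\,Z_e^{i\flat}+O(\eta\rho A^C|e|).
\]
Indeed, the term $(e_P,0)$ contributes an error $O(\eta\rho|e|)$. The other term is exact at $P=0$. Moving to $P$ is a displacement by $\rho|P|$ at height $s\gtrsim h$, which changes it by $O(h\cdot\eta h^{-1}\cdot\rho|P||e|)$.

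The pullback $Y^i$ of $Z^i_{\tilde e}$ therefore differs from $Z_e^{i\flat}$ by $O(\eta A^C|e|)$ in the $P$ directions, and by $O(\eta A^C|e|\rho/h)$ in the $T$ directions. All these bounds hold in $C^2$. By the chain rule,
\[
(\mc L_{\tilde e}U)\circ\Gamma=\sum_i\nabla^2u_0(Y^i,\overline{Y^i})-\nabla u_0\cdot(\nabla\Gamma)^{-1}\sum_i\nabla^2\Gamma(Y^i,\overline{Y^i}).
\]
The tensor $\nabla^2\Gamma$ is $O(h^2)$ and involves only the $T$ directions. Also $\mc L_e^\flat\Gamma=0$, because $\hat\ell$ is harmonic. So the last sum is $O(\eta A^Ch\rho|e|^2)$. We conclude that
\begin{equation}\label{almost}
\mc L_e^\flat u_0+\mc E_eu_0\le0\qquad\text{almost everywhere},
\end{equation}
where $\mc E_e$ is a second-order operator with no term of order zero, whose coefficients have $C^2$ norm at most $\eta^{1/2}|e|^2$.

\medskip
\noindent\underline{Step 2. Harnack's inequality.} The box $\fB$ is the image of a fixed connected domain under
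\[
\mc A(P,T)=(x+k\nu T+lP,\ t+kT).
\]
The linear part of $\mc A$ is a real $n\times n$ matrix acting on $(\R^3)^n$, and such maps permute the operators $\mc L_e^\flat$. Sum \eqref{almost} over a suitable basis. We find that $u_0\circ\mc A$ is a nonnegative supersolution of an operator whose coefficients are within $\eta^{1/4}$ of those of the Laplacian in $C^2$. The weak Harnack inequality \cite[Theorem 8.18]{GT01} bounds the mean of such a function on a compact connected subset by a constant times its infimum there. Thus
\begin{equation}\label{weakH}
\avg_\fB u_0\lesssim_n\inf_\fB u_0.
\end{equation}
The same holds for the larger box in which $l$, $4k$, $k/4$ are replaced by $2l$, $5k$, $k/6$.

Let $\B'=\{|P|,|T|<2A,\ |\tau|>1/6\}$. This set is covered by $A^C$ of the larger boxes, with $\nu=0$ and $l=A$. Any two of them are joined by a chain of $O(\log A)$ such boxes, in which neighbors overlap in a fixed proportion of their volumes. Hence
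\begin{equation}\label{crude}
\int_{\B'}u_0\le A^C\inf_{\B'}u_0.
\end{equation}

\medskip
\noindent\underline{Step 3. Comparison of charts.} By \eqref{linebound}, for complex $\sigma$ with $|\sigma|\lesssim hA$,
\[
\tilde\ell(\sigma)=\ell_{[ht]}(\sigma)+\rho(x+\nu\sigma/h,0)+O(\eta^{1/2}A^C\rho).
\]
Pass to the lifts and use \eqref{rebase}. We find that $\mc A^{-1}\circ\Gamma^{-1}\circ\Gamma_{\tilde\ell,kh,l\rho}$ is within $\eta^{1/4}$ of the identity on $B$. So the image of $B$ under this map lies in $2B$, and by Brouwer's theorem it contains $\frac12B$. Since $\mc A(2B)\subset\fB$, it follows from \eqref{weakH} that \eqref{harnack} holds for $u_0$.

\medskip
\noindent\underline{Step 4. Removing the error.} Let $u_1$ be a mollification of $u_0$ at a small scale depending only on $n$. Mollify \eqref{almost}, integrate by parts in the error term, and use \eqref{crude}. This gives $\mc L_e^\flat u_1\le m|e|^2$ on $\B$, where $m=\eta^{1/2}A^C\inf_{\B'}u_0$. Put
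\[
u=u_1+m(2A^2-|P|^2-|T|^2).
\]
Then $\mc L_e^\flat u\le0$. The added term lies between $0$ and $\inf_{\B'}u_0$. By \eqref{weakH} for the larger boxes, $u$ satisfies \eqref{harnack}. The $C^1$ bound follows from $0\le U\le1$.
\end{proof}

\subsection{Changing the height}

\begin{lemma}\label{cylinder}
Let $k\ge10$ and $m\geq 0$. Let $v\ge0$ be smooth on $\{|T|<4k,\ |\tau|>1/4\}$, with $\Delta v\le m$. Put $\mc O=\{|T|<4k,\ |\tau|>k/4\}$. Then
\begin{align}
\frac1k\int_{|t|\le k,\ 1\le|\tau|\le2}v&\lesssim(\log k)\Big(\avg_{\mc O}v+k^2m\Big),\label{up}\\
\inf_{\mc O}v&\lesssim(\log k)\Big(\inf_{|t|\le k,\ 1\le|\tau|\le2}v+k^2m\Big).\label{down}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cylinder}]
Adding $m(16k^2-|T|^2)$ to $v$, we may assume $m=0$. For $1/2\le r\le2$, the function
\[
b(T)=\cos(t/k)\,e^{|\tau|^2/k^2}\log(|\tau|/r)
\]
is positive and subharmonic on $\{|t|<\pi k/2,\ r<|\tau|<k\}$. It is $O(\log k)$, and it vanishes on the boundary except where $|\tau|=k$. The maximum principle, with $r=1/2$, gives \eqref{down}.

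For \eqref{up}, multiply $b$ by a smooth cutoff in $|\tau|/k$ that equals $1$ for $|\tau|\le k/2$ and vanishes near $|\tau|=k$. Call the product $\tilde b$. It vanishes on the whole boundary. Its inward normal derivative is nonnegative, and is $\gtrsim1$ on $\{|\tau|=r,\ |t|\le k\}$. By Green's identity,
\[
\int_{|\tau|=r,\ |t|\le k}v\lesssim\int(\tilde b\Delta v-v\Delta\tilde b)\lesssim\frac{\log k}{k^2}\int_{\mc O}v.
\]
Now integrate over $1\le r\le2$.
\end{proof}

\begin{corollary}\label{moves}
Let $\ell$ be a line, $h\ge\delta$ and $\rho\le\eta h$.
\begin{enumerate}
\item[(1)] If $h\le c_n/10$, $|t|\le1$ and $1\le k\le2$, then $W(\ell_{[ht]};kh,\rho)\simeq_nW(\ell;h,\rho)$.
\item[(2)] If $h\le\eta$ and $10\le k\le K^2$, then
\[
\frac1k\int_{-k}^kW(\ell_{[ht]};h,\rho)\,dt\lesssim L\,W(\ell;kh,\rho)\qquad\text{and}\qquad W(\ell;kh,\rho)\lesssim L\,W(\ell;h,\rho).
\]
\end{enumerate}
\end{corollary}

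\begin{proof}[Proof of Corollary \ref{moves}]
For (1), use \eqref{harnack} with $A=10$. The boxes $\fB(0,0,0;1,1)$ and $\fB(0,t,0;k,1)$ overlap in a fixed proportion of their volumes. For (2), take $A=10k$. The function $v(T)=\int_{|P|<1}u(P,T)\,dP$ is superharmonic. Apply Lemma \ref{cylinder} to it, and then \eqref{harnack}.
\end{proof}

\begin{lemma}\label{directions}
Let $\eta^3\le h\le\eta^2$ and $\delta\le\rho/\eta\le\eta^3$. Put $W^*(\omega)=\sup_{X\in\D}W(\ell^{X,\omega};h,\rho)$. If $\omega$ runs through a $\rho/\eta$-separated subset of $\{|\omega|\le1/2\}$, then
\[
\rho^d\sum_\omega W^*(\omega)^n\lesssim\eta^{-C}|E_\delta|.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{directions}]
For each $\omega$, choose a line $\ell=\ell^{X,\omega}$ that attains the supremum up to a factor $2$. Let $\ell^\omega$ be the same line with base point $(\omega,0)$.

Using Corollary \ref{moves}(1), we raise the height from $h$ to a small dimensional constant, move the base point along the line to $(\omega,0)$, and lower the height to $\eta$. This takes $O_n(\log(1/\eta))$ steps and costs a factor $\eta^{-C}$. We then lower the height to $h_0=\rho/\eta$, by $O(\epsilon^{-2})$ applications of the second inequality in Corollary \ref{moves}(2). Altogether,
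\[
W^*(\omega)\lesssim\eta^{-C}W(\ell^\omega;h_0,\rho).
\]

The set $\Gamma_{\ell^\omega,h_0,\rho}(B)$ has volume $\simeq h_0^3\rho^{3d}$, and on it $s\simeq|y_n|\simeq h_0$. It lies within $O(h_0)$ of the point $x=(\omega,0)$, $z=0$. So these sets have bounded overlap as $\omega$ varies. Proposition \ref{weight}(c) gives
\[
h_0^{-2d}\rho^{3d}\sum_\omega W(\ell^\omega;h_0,\rho)^n\lesssim L^{3n}|E_\delta|,
\]
and $h_0^{-2d}\rho^{3d}=\eta^{2d}\rho^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kakeya}]
Write $N^{-1}$ for the thickness of the tubes, and put $\delta=(N\eta)^{-1}$. Cover $\supp(a)$ by $O(\eta^{-C})$ products of balls of radius $c_0\eta$, centered in $\supp(a)$, and apply Proposition \ref{normal} to each. It suffices to bound, with constant $O(\eta^{-C})$, the maximal function in $|\omega|\le1/10$ associated with the tubes
\[
\mathsf T=\{X\in\tfrac1{10}\D:|\nabla_\omega\psi(X,\omega)-v|\lesssim\delta\}.
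\]
Replace $|f|$ by its averages over the cubes of a $\delta$-grid, which enlarges the tubes by a constant factor. Then split it into $O(L)$ dyadic level sets and a part bounded by $\|f\|_n$. We may thus assume that $f=\mathbf 1_{E'}$, where $E'\subset\frac15\D$ is a union of $\delta$-cubes.

Let $X\in\mathsf T$ and $\ell=\ell^{X,\omega}$. By Proposition \ref{normal}, each slice $X_n=\text{const}$ of $\mathsf T$ lies within $C_1\delta$ of the corresponding point of $\ell$, where $C_1\lesssim1$. Let $E$ be the $C_1\delta$-neighborhood of $E'$, and take $\rho=\eta\delta$. By Proposition \ref{weight}(b), we have $W(\ell_{[\sigma]};\delta,\rho)=1$ whenever $\ell(\sigma)\in E$. Hence
\[
\delta^{-d}|\mathsf T\cap E'|\lesssim\int_{\{\sigma:\,\ell(\sigma)\in\frac14\D\}}W(\ell_{[\sigma]};\delta,\rho)\,d\sigma.
\]

Integrate the first inequality of Corollary \ref{moves}(2) along $\ell$, with $k=K^2$. Repeat this $O(\epsilon^{-2})$ times, until the height $h$ lies in $[\eta^3,\eta^2]$. The range of $\sigma$ grows by $O(\eta^2)$ in total, so $\ell(\sigma)$ stays in $\D$. We obtain
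\[
\delta^{-d}|\mathsf T\cap E'|\lesssim L^{O(\epsilon^{-2})}W^*(\omega).
\]
By Lemma \ref{directions}, $\|W^*\|_n^n\lesssim\eta^{-C}|E'|$. Since $\eta=N^{-\epsilon}$ and $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{A weighted estimate for the Schr\"odinger equation}\label{sec:flat}

Everything in this section is flat. We write $P=(x,z')\in\R^d\times\C^d$, $T=(t,\tau)$ and $s=|\tau|$. Let $g$ be a function on $\R^d$ with $\hat g\in C_c^\infty$, and put
\[
\Phi(\zeta,\sigma)=(2\pi)^{-d}\int e^{\zeta\cdot\nu-\sigma|\nu|^2/2}\hat g(\nu)\,d\nu,\qquad(\zeta,\sigma)\in\C^d\times\C.
\]
Thus $\Phi(ix,it)=e^{it\Delta/2}g(x)$. For $\tau\ne0$, write $z'\bar\tau/s=\lambda+i\lambda'$ with $\lambda,\lambda'\in\R^d$, and define
\begin{align}
\mu(P,T)&:=s^{-d}e^{-|z'|^2/s}|\Phi(\lambda+ix,s+it)|^2\notag\\
&\phantom{:}=s^{-d}\,\Big|(2\pi)^{-d}\int e^{ix\cdot\nu-it|\nu|^2/2}\,e^{-|z'-\tau\nu|^2/(2s)}\,\hat g(\nu)\,d\nu\Big|^2.\label{mu}
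\end{align}
The next lemma is the Schr\"odinger version of the conserved tensor of \cite{OAI26}; compare \cite[Section 2.1]{Wan26}.

\begin{lemma}\label{current}
Off the zero set of $\mu$ there is a function $e(P,T)\in\C^{2n}$, with $|e|\lesssim1+|z'|/s+|\nabla_\zeta\Phi|/|\Phi|$, such that
\[
\Delta_T\int u\,\mu\,dP=\int\mu\,\mc L^\flat_{e(P,T)}u\,dP\qquad(\tau\ne0)
\]
for every smooth $u$ that is compactly supported in $P$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{current}]
Let $\qi,\qj,\qk$ be the quaternion units. Write $z_j=\alpha_j+i\beta_j$, with $x_n=t$ and $z_n=\tau$, and put
\[
\mathbf D_j=\qi\,\partial_{x_j}+\qj\,\partial_{\alpha_j}+\qk\,\partial_{\beta_j}.
\]
The operators $\mc L_e^\flat$ are exactly the constant coefficient operators $|\sum_j\mathbf D_jw_j|^2$ with $w\in\mathbb H^n$, and $|w|=|e|$. To see this, note that
\[
\begin{pmatrix}Z_e^{0\flat}\\Z_e^{1\flat}\end{pmatrix}=\sum_j\begin{pmatrix}2\partial_{z_j}&\partial_{x_j}\\-\partial_{x_j}&2\partial_{\bar z_j}\end{pmatrix}\begin{pmatrix}e_j'\\e_j''\end{pmatrix}.
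\]
In the $2\times2$ matrix model of $\mathbb H$, the coefficients of $\partial_{x_j},\partial_{\alpha_j},\partial_{\beta_j}$ here are three orthonormal quaternions. A suitable left and right multiplication by unit quaternions takes them to $\qi,\qj,\qk$.

Let $G=\log\Phi$ locally, and let subscripts $j,k,\sigma$ denote derivatives in $\zeta_j,\zeta_k,\sigma$. Then
\begin{equation}\label{heat}
2G_\sigma+\sum_{k\le d}(G_{kk}+G_k^2)=0.
\end{equation}
Regard $z_j$ and $\tau$ as elements of $\R+\qi\R$, and put $\qn=(\tau/s)\qk$. Define $w_n=1$ and, for $j\le d$,
\[
w_j=\tfrac12(p_j+q_j),\qquad p_j=z_j/\tau,\qquad q_j=\re G_j-\qn\im G_j.
\]
The products $w_j(\re\Phi-\qn\im\Phi)$ are smooth. Hence $\mu w_k\overline{w_j}$ extends smoothly across the zeros of $\mu$. We claim that
\begin{equation}\label{closed}
\sum_{k=1}^n\mathbf D_k(\mu w_k\overline{w_j})=0\qquad(1\le j\le n).
\end{equation}

The claim implies the lemma. Indeed, let $\mathsf A$ be the real symmetric coefficient matrix of the operator $\mu|\sum\mathbf D_jw_j|^2$. Its entries are $\re(\overline{\mathbf u}\,\mathbf v\,\mu w_k\overline{w_j})$ with $\mathbf u,\mathbf v\in\{\qi,\qj,\qk\}$. By \eqref{closed}, $\mathsf A$ is divergence free, so $\operatorname{tr}(\mathsf A\nabla^2u)=\operatorname{div}\operatorname{div}(u\mathsf A)$. The block of $\mathsf A$ that belongs to $T$ is $\mu I_3$. It remains to integrate in $P$.

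To prove \eqref{closed}, it suffices by the product rule to show that, where $\mu\ne0$,
\begin{equation}\label{two}
\sum_{k=1}^n\big((\mathbf D_k\log\mu)w_k+\mathbf D_kw_k\big)=0\qquad\text{and}\qquad\mc D\overline{w_j}=0,
\end{equation}
where $\mc D=\sum_{k=1}^n(\qi w_k\partial_{x_k}+\qj w_k\partial_{\alpha_k}+\qk w_k\partial_{\beta_k})$. The rotation $z\mapsto e^{i\theta}z$ acts on all these expressions through conjugation by $e^{\qi\theta/2}$. So we may compute at a point where $\tau=s>0$. There
\[
\lambda=\alpha,\quad\qn=\qk,\quad\partial_{\alpha_n}\lambda=0,\quad\partial_{\beta_n}\lambda=\beta/s,\quad\partial_{\beta_n}\qn=-\qj/s.
\]
Identify the imaginary unit in the values of $G$ with $\qk$, so that $q_j=\overline{G_j}$. Since $\qi\partial_x+\qj\partial_\alpha=\qj(\partial_\alpha+\qk\partial_x)$, we find for $k\le d$ that
\[
\mathbf D_k\log\mu=2\qj(q_k-\overline{p_k}),\qquad\mathbf D_kw_k=\qj(s^{-1}+\overline{G_{kk}}),
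\]
while
\[
\mathbf D_n\log\mu=\qj\Big(2\overline{G_\sigma}+\sum_{k\le d}|p_k|^2-\frac ds\Big)+\frac{2\qk}s\sum_{k\le d}\beta_k\re q_k.
\]
Moreover,
\[
(q_k-\overline{p_k})(p_k+q_k)=q_k^2-|p_k|^2+\frac{2\qi}s\beta_k\re q_k.
\]
Adding these terms and using $\qj\qi=-\qk$ and \eqref{heat}, we get the first identity in \eqref{two}.

For the second, let $j\le d$. Each $w_k$ with $k\le d$ lies in the span of $1,\qi,\qk$. Its $\qi$ component is $\beta_k/(2s)$, and its $\qk$ component is $-\frac12\im G_k$. Therefore
\[
\mc D\overline{p_j}=\frac1s(\qj w_j-\qk w_j\qi)=-\frac\qi s\im G_j.
\]
Also $\qi w_k\qk+\qj w_k=-\qk\beta_k/s$ and $\qi\qk+\qj=0$, so
\[
\mc D\overline{q_j}=\sum_{k\le d}(\qi w_k\qk+\qj w_k)G_{jk}+(\qi\qk+\qj)G_{j\sigma}+\frac\qk s\Big(\sum_{k\le d}\beta_kG_{jk}-\qj\im G_j\Big)=\frac\qi s\im G_j.
\]
The two expressions cancel.
\end{proof}

\begin{lemma}\label{onestep}
Let $u$ be as in Proposition \ref{flatten} with $A=K^4$, and write $u[x,t,\nu;k,l]$ for its mean over $\fB(x,t,\nu;k,l)$. Let $\{\nu_\theta\}$ be $K^{-1}$-separated points with $|\nu_\theta|\le n$. Let $\varphi_\theta(\nu)=\varphi(K(\nu-\nu_\theta))$ for a fixed test function $\varphi$. Suppose that the functions $g_\theta$ are $O(1)$ and supported in $\{|x|\le K^2\}$, and put $g=\sum_\theta\varphi_\theta(D)g_\theta$. Then for $|t_0|\le K^2$,
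\begin{multline*}
K^{-2}\int_{|x|,|t-t_0|\le K^2}|e^{i(t-t_0)\Delta/2}g(x)|^2\,u[x,t,0;1,1]\,dx\,dt\\
\lessapprox\sum_\theta\int|g_\theta(x)|^2\,u[x,t_0,\nu_\theta;K^2,K]\,dx+\negl.
\end{multline*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{onestep}]
By a translation we take $t_0=0$. Let $\chi(P)\geq 0$ be a smooth cutoff that equals $1$ for $|P|\le K^3$ and vanishes for $|P|\ge2K^3$. Put
\[
v(T)=\int\chi u\mu\,dP,\qquad|T|<4K^2,\ s>1/4.
\]
For such $T$ and $|P|\ge K^3$, both $\mu$ and $\mu|e|^2$ are negligible. This follows from \eqref{mu}, by Gaussian decay when $z'$ is large and by integration by parts in $\nu$ when $x$ is large. Since $\mc L_e^\flat u\le0$, Lemma \ref{current} gives $\Delta v\le\negl$. By \eqref{up} with $k=K^2$,
\begin{equation}\label{vup}
K^{-2}\int_{|t|\le K^2,\ 1\le s\le2}v\lesssim L\avg_{\mc O}v+\negl.
\end{equation}

We first bound the left side from below. Let $1\le s\le2$ and $|z'|\le1$. The reciprocal of the Gaussian in \eqref{mu} has bounded derivatives near the support of $\hat g$. So $e^{it\Delta/2}g$ is the convolution in $x$ of the integral in \eqref{mu} with a uniformly Schwartz kernel. Hence
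\[
|e^{it\Delta/2}g(x)|^2\lesssim\int_{|x_1-x|<K^\epsilon}\mu(x_1,z',t,\tau)\,dx_1+\negl.
\]
Apply \eqref{harnack} to the box $\fB(x,t,0;1,2K^\epsilon)$. It shows that $u[x,t,0;1,1]\lessapprox u(x_1,z',t,\tau)$ for all $x_1$ in this integral. Integrating in $x,t,z',\tau$, we see that the left side in the lemma is $\lessapprox$ the left side of \eqref{vup}, up to a negligible term.

Next let $T\in\mc O$, so that $s\simeq K^2$. The contribution of $\theta$ to the integral in \eqref{mu} is the integral of $g_\theta(x_1)$ against a kernel of size $O(K^{-d})$. By Gaussian decay and integration by parts, this kernel is negligible unless $|P-x_1-\nu_\theta T|<K^{1+\epsilon}$. For given $z'$ and $\tau$, this condition leaves $\lessapprox1$ values of $\theta$. By the Cauchy--Schwarz inequality,
\[
\mu(P,T)\lessapprox K^{-3d}\sum_\theta\int_{|P-x_1-\nu_\theta T|<K^{1+\epsilon}}|g_\theta(x_1)|^2\,dx_1+\negl.
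\]
It follows that
\[
\avg_{\mc O}v\lessapprox\sum_\theta\int|g_\theta(x_1)|^2\,u[x_1,0,\nu_\theta;K^2,K^{1+\epsilon}]\,dx_1+\negl.
\]
By \eqref{harnack}, the last mean is comparable to the infimum over the same box, which is at most $u[x_1,0,\nu_\theta;K^2,K]$.
\end{proof}

\section{Finishing the proof of Theorem \ref{main}}\label{sec:finish}

Let $\psi$ be given by Proposition \ref{normal}, with $\Sigma=I$, and put $\Lambda=N\eta^2$. Let $\chi_\D$ be a bump function adapted to $\frac14\D$ that equals $1$ on $\frac1{10}\D$. Define
\[
Sf(X)=\chi_\D(X)\int e^{i\Lambda\psi(X,\omega)}f(\omega)\,d\omega,
\]
where $f$ is supported in $\{|\omega|\le1/10\}$ and $\|f\|_{p_0}=1$. For a dyadic number $r$, put
\[
h(r)=\frac1{\Lambda r^2},\qquad\rho(r)=\frac1{\Lambda r}.
\]
Let $r_0$ be the dyadic number in $(\eta/2,\eta]$, and let $\delta=h(r_0)\simeq N^{-1}\eta^{-4}$. We will show that for every nonempty measurable set $E\subset\D$,
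\begin{equation}\label{goal}
\int_E|Sf|^2\lesssim\eta^{-C}N^{-d}|E_\delta|^{1/n}.
\end{equation}

Let $U$ be the weight associated with $E$ and $\delta$. For a dyadic cube $\theta$ of side $r$ and center $\omega_\theta$, put $f_\theta=f\mathbf 1_\theta$ and
\[
W_\theta(X)=W(\ell^{X,\omega_\theta};h(r),\rho(r)),\qquad I(r)=\sum_{\theta\text{ of side }r}\int|Sf_\theta|^2W_\theta.
\]

\begin{lemma}\label{iterate}
If $r\le r_0$ and $h(r/K)\le\eta^2$, then $I(r)\lessapprox I(r/K)+\negl$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{iterate}]
Write $h=h(r)$ and $\rho=\rho(r)$, so that $\rho/h=r\le\eta$. Fix a cube $\theta$ of side $r$ that meets the support of $f$, and a point $X_0\in\frac12\D$. Let $\ell=\ell^{X_0,\omega_\theta}$, and use the coordinates
\[
X(x,t)=\ell(ht)+\rho(x,0),\qquad\omega=\omega_\theta-r\nu,\qquad|x|,|t|\le K^2.
\]
These points lie in $\D$, because $K^2h\le\eta^2$. Below, $\theta'$ runs through the dyadic subcubes of $\theta$ of side $r/K$, and $\nu_{\theta'}$ is the value of $\nu$ at the center of $\theta'$.

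Let $u$ be given by Proposition \ref{flatten} for $\ell,h,\rho$ and $A=K^4$. By \eqref{slope},
\[
V(X(x,t),\omega_\theta-r\nu)-V(\ell(ht),\omega_\theta)=r(\nu+O(\eta)).
\]
Since $V(\ell(ht),\omega_\theta)$ is the slope of $\ell_{[ht]}$, \eqref{harnack} gives
\begin{equation}\label{weights}
W_\theta(X(x,t))\simeq u[x,t,0;1,1],\qquad W_{\theta'}(X(x,t))\simeq u[x,t,\nu_{\theta'};K^2,K].
\end{equation}

We now expand the phase. By Taylor's formula and Proposition \ref{normal}(i),
\[
\Lambda\big(\psi(X,\omega)-\psi(X,\omega_\theta)\big)=-\rho^{-1}\nu\cdot\nabla_\omega\psi(X,\omega_\theta)+h^{-1}Q(X,\nu),
\]
where $Q(X,\nu)=|\nu|^2/(2X_n)+O(\eta)$ in every $C^k$. Subtract the value at $X=X_0$, which depends only on $\nu$. By Proposition \ref{normal}(ii), we may replace $\nabla_\omega\psi(X_0,\omega_\theta)$ by $\nabla_\omega\psi(\ell(ht),\omega_\theta)$ with a negligible error. What remains is
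\[
-\nu\cdot\frac{\nabla_\omega\psi(X(x,t),\omega_\theta)-\nabla_\omega\psi(X(0,t),\omega_\theta)}\rho+\frac{Q(X(x,t),\nu)-Q(X_0,\nu)}h.
\]
Since $X_n=1+O(\eta)$, this equals $x\cdot\nu-t|\nu|^2/2$ plus an error whose gradient in $(x,t)$ is $O(\eta K^2)$. The derivatives of order $k\ge2$ of the error are $O(K^2h^{k-1})$. So for every $k\ge1$, its derivatives of order $k$ are $O(K^{-2k})$.

Let $\beta$ be a bump function adapted to $\{|x|,|t|\le K^2/4\}$ that equals $1$ on $\{|x|,|t|\le K^2/8\}$. Put
\[
g_{\theta'}(x,t)=\beta(x,t)\,e^{-i\Lambda\psi(X(x,t),\omega_\theta)}\,Sf_{\theta'}(X(x,t)).
\]
Up to a negligible error, $g_{\theta'}$ is a superposition, with total mass $O(1)$, of functions $e^{i(x\cdot\nu-t|\nu|^2/2)}b_\nu(x,t)$. Here $|\nu-\nu_{\theta'}|\le n/K$, and each $b_\nu$ is a bump function at scale $K^2$. The Fourier transform of $b_\nu$ is negligible outside the ball of radius $K^{\epsilon-2}$.

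Choose a test function $\varphi$ and a Schwartz function $\gamma$ such that $\varphi$ and $\hat\gamma$ equal $1$ on sufficiently large balls. Then
\[
g_{\theta'}(\cdot,t)=K^{\epsilon-2}\int\gamma\big(K^{\epsilon-2}(t-t_0)\big)\,e^{i(t-t_0)\Delta/2}\varphi_{\theta'}(D)g_{\theta'}(\cdot,t_0)\,dt_0+\negl.
\]
Sum over $\theta'$, apply the Cauchy--Schwarz inequality in $t_0$, and use Lemma \ref{onestep} for each $|t_0|\le K^2/4$. By \eqref{weights}, the result is
\[
\int\beta^2\,\big(|Sf_\theta|^2W_\theta\big)(X(x,t))\,dx\,dt\lessapprox\sum_{\theta'\subset\theta}\int\beta^2\,\big(|Sf_{\theta'}|^2W_{\theta'}\big)(X(x,t))\,dx\,dt+\negl.
\]

It remains to sum over $X_0$. The Jacobian of $(x,t)\mapsto X(x,t)$ is comparable to $h\rho^d$. In the coordinates $(-\rho^{-1}\nabla_\omega\psi(X,\omega_\theta),\,h^{-1}X_n)$ on $\D$, this map is a translation up to an error $O(\eta K^2)$. So we can choose points $X_0$ such that the images of $\{\beta=1\}$ cover $\frac14\D$ and the images of $\supp\beta$ have bounded overlap. Summing over these points and over $\theta$ proves the lemma.
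\end{proof}

\begin{proof}[Proof of \eqref{goal}]
For cubes of side $r_0$, Proposition \ref{weight}(b) gives $W_\theta=1$ on $E$. By the Cauchy--Schwarz inequality, $\int_E|Sf|^2\lesssim\eta^{-d}I(r_0)$.

Apply Lemma \ref{iterate} repeatedly, until we reach a scale $r$ with $K^{-2}\eta^2<h(r)\le\eta^2$. There are at most $\epsilon^{-2}$ steps, and each loses a factor $O(K^{C\epsilon})$. So the total loss is $O(\eta^{-C})$.

At the final scale, Lemma \ref{directions} applies with $h=h(r)$ and $\rho=\rho(r)$, and we have $\rho/\eta\le r\le\eta^{-3}\rho$. For each fixed $X_n$, the mixed Hessian of $\psi$ in $(X',\omega)$ is $-I+O(\eta)$. H\"ormander's $L^2$ estimate \cite{Hor73} therefore gives $\|Sf_\theta\|_2^2\lesssim\Lambda^{-d}\|f_\theta\|_2^2$. Since $\frac1n+\frac2{p_0}=1$, H\"older's inequality and Lemma \ref{directions} yield
\[
I(r)\lesssim\Lambda^{-d}\sum_\theta W^*(\omega_\theta)\|f_\theta\|_2^2\le\Lambda^{-d}\Big(r^d\sum_\theta W^*(\omega_\theta)^n\Big)^{1/n}\lesssim\eta^{-C}N^{-d}|E_\delta|^{1/n}.
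\]
The negligible terms are absorbed because $|E_\delta|\gtrsim\delta^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\|f\|_{p_0}=1$, and tile $\R^n$ by cubes $Q$ of side $1/N$. By Sobolev's inequality,
\[
\sup_Q|T_Nf|^2\lesssim\sum_{|\alpha|\le n}\avg_Q|N^{-|\alpha|}\partial^\alpha T_Nf|^2.
\]
Each operator $N^{-|\alpha|}\partial^\alpha T_N$ has phase $\phi$ and a uniformly smooth amplitude supported in $\supp(a)$.

By a partition of unity, we split each amplitude into $O(\eta^{-C})$ pieces, supported in products of balls of radius $c_0\eta$ centered in $\supp(a)$. We expand each piece in a Fourier series to separate $\bfx$ from $\xi$. Proposition \ref{normal} then turns each term into an operator of the form $S$. If $E'$ is a union of cubes $Q$, then the $\delta$-neighborhood of its image in each chart has measure $O(\eta^{-C}|E'|)$. So \eqref{goal} gives
\[
\sum_{Q\subset E'}|Q|\sup_Q|T_Nf|^2\lesssim\eta^{-C}N^{-d}|E'|^{1/n}.
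\]
Take $E'$ to be the union of the cubes on which $\sup_Q|T_Nf|>\lambda$. We obtain
\[
|\{|T_Nf|>\lambda\}|\lesssim\eta^{-C}N^{-n}\lambda^{-p_0}.
\]
The function $T_Nf$ is $O(1)$ and supported in the unit ball. Summing over dyadic $\lambda\ge N^{-n}$ gives $\|T_Nf\|_{p_0}\lesssim N^{-n/p_0+C\epsilon}$. Since $\epsilon$ is arbitrary, this is the endpoint estimate.

Finally we remove the loss $N^\epsilon$. Let $B(\bfx_0,r)$ be a ball with $1/N\le r\le1$ that meets the $\bfx$-support of $a$. For small $r$, consider the phase
\[
r^{-1}\big(\phi(\bfx_0+r\bfx;\xi)-\phi(\bfx_0;\xi)\big)
\]
and the amplitude $a(\bfx_0+r\bfx;\xi)$, multiplied by a fixed cutoff in $\bfx$. They satisfy the hypotheses of the theorem with uniform constants. Apply the endpoint estimate to them with $Nr$ in place of $N$, and interpolate with the trivial bound on $L^\infty$. This gives
\[
\|T_Nf\|_{L^q(B(\bfx_0,r))}\lesssim_\epsilon(Nr)^\epsilon N^{-n/q}\|f\|_q\qquad\text{for all }q\ge p_0\text{ and }\epsilon>0.
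\]
For $r\simeq1$ the same bound follows without rescaling. The $\epsilon$-removal lemma of Guth, Hickman and Iliopoulou \cite[Section 12]{GHI19} states that this family of local estimates, for all balls of radius between $1/N$ and $1$, implies \eqref{mainest} for every $q>p_0$.
\end{proof}

\end{document}
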